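\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\Sch}{{\mathcal S}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Hom}{\operatorname{Hom}}
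\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Mov}{\operatorname{Mov}}
\newcommand{\wgt}{\operatorname{wt}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\sub}{\subset}
\newcommand{\ot}{\otimes}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1}.}

\title[Convergence and poles of Schwartz $\kappa$-densities]
{Schwartz $\kappa$-densities on the stack of $G$-bundles: the exact range of convergence and meromorphic continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split reductive group and $C$ a curve of genus $\ge 2$ over an arbitrary local field.
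For every very stable $G$-bundle and every open substack of finite type in the stack of $G$-bundles with fixed determinant,
we determine exactly for which $\kappa\in\C$ the orbital integrals of Schwartz $\kappa$-densities converge.
We prove that these integrals become entire in $\kappa$ after division by an explicit product of local zeta factors,
and that the result is smooth on the very stable locus for all $\kappa$.
In particular, the range $\Re(\kappa)\ge 1/2$ predicted by Braverman and Kazhdan is correct and cannot be enlarged.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper, $F$ is a local field of any characteristic, $C$ is a smooth projective geometrically connected curve of genus $g\ge 2$ over $F$,
and $G$ is a split connected reductive group with derived group $G'$. We fix a $G/G'$-bundle $L_0$ on $C$ and write $\Bun$ for the stack of $G$-bundles $E$
with an isomorphism $E/G'\simeq L_0$. For semisimple $G$ this is $\Bun_G$, and for $G=\GL_n$ it is the stack of vector bundles with determinant $L_0$.
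Its canonical bundle is denoted by $\om$.

The spaces $\Sch(\Bun,|\om|^\kappa)$ of Schwartz $\kappa$-densities are among the basic objects of the analytic Langlands program (see \cite{BK}).
Such a density is represented by a Schwartz section $\varphi$ of $|\om|^\kappa$ on $X(F)$, where $\UU=[X/H]$ is an open substack of finite type and $H$ is a general linear group.
Its value at the bundle $E$ corresponding to $x\in X(F)$ should be the orbital integral
\begin{equation}\label{orb-eq}
\pi_\kappa(\varphi)(E)=\int_{H(F)}h^{-1}\varphi(hx)\,dh
\end{equation}
(and zero if $E\notin\UU$). Braverman and Kazhdan conjectured, as a part of \cite[Conj.\ 3.5(1)]{BK}, that for $\Re(\kappa)\ge 1/2$ these integrals converge and are smooth on the locus of very stable bundles.
Braverman, Kazhdan and Polishchuk \cite{BKP} proved this for vector bundles of rank $2$, with convergence for almost all $E$.%
\footnote{They work on the coarse moduli space. Up to a constant, their density is the average of \eqref{orb-eq} over the compact group $F^*/F^{*2}$, which rescales the isomorphism $\det(E)\simeq L_0$.}
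The later papers \cite{KP1,KP2,Pol} study the behavior near stable bundles of rank $2$, the $L^2$-property of stacks, and Hecke operators for $\PGL_2$.

We determine what happens at very stable bundles for all $\kappa\in\C$ and all $G$. For vector bundles of any rank the answer is a slope condition (Corollary \ref{vb-cor}):
if $E$ is very stable, then \eqref{orb-eq} converges absolutely for all $\varphi$ on $X(F)$ {\it if and only if}
$$\Re(\kappa)>\frac12-\frac{g-1}{2(\mu(E/B)-\mu(B))}$$
for every proper nonzero subbundle $B\sub E$ such that $B\oplus E/B$ lies in $\UU$.

For general $G$, to a reduction of degree $d$ to the $i$th maximal parabolic subgroup we attach the number
$$\kappa_{i,d}=\frac12-\frac{(g-1)\ell_i}{d},$$
where $\ell_i$ is a positive integer given by the root datum. The reductions of $E$ whose Levi quotient also occurs in an opposite reduction of a bundle from $\UU$
give a finite set $N(E,\UU)$ of pairs $(i,d)$ (see Sec.\ \ref{par-sec}). Our main result, Theorem \ref{main-thm}, says that the abscissa of convergence of \eqref{orb-eq} is the largest of these $\kappa_{i,d}$, that
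$$\pi_\kappa(\varphi)(E)\Big/\prod_{(i,d)\in N(E,\UU)}\zeta_F\big(d(\kappa-\kappa_{i,d})\big)$$
is an entire function of $\kappa$, and that the continuation is smooth in $E$. Here $\zeta_F$ is the local zeta factor of $F$. Thus we get a map
$$\pi_\kappa:\Sch(\Bun,|\om|^\kappa)\to C^\infty(\Bun^{vs}(F),|\om|^\kappa)$$
for every $\kappa$ outside an explicit countable subset of the half-plane $\Re(\kappa)<1/2$.
For $\Re(\kappa)\ge 1/2$ it is given by convergent integrals at every very stable bundle.

In Theorem \ref{sharp-thm} we show that the bound $1/2$ is optimal at each very stable bundle having a reduction to a proper parabolic subgroup.
We also show, in characteristic zero and for vector bundles, that all the numbers $\kappa_{i,d}$ above are actual poles of $\pi_\kappa$.
We do not claim that the remaining poles of the zeta factors all occur, and we do not consider the $\kappa$-boundedness of $\Bun$, which is the other part of \cite[Conj.\ 3.5(1)]{BK}.

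The proof has two geometric ingredients. We compactify the orbits by a variant of the Drinfeld--Lafforgue--Vinberg compactification (see \cite{Sch2}), and show by means of Hecke modifications
that it is locally a product over the very stable locus. Next, we show that each boundary point has a transversal slice contracted by $\G_m$. An induction then reduces \eqref{orb-eq} to Tate integrals.
The use of one-parameter groups of automorphisms comes from \cite{BKP} and \cite{DG}. In rank $2$ the numbers $\kappa_{i,d}$ already appear in \cite{BKP}, as the values which the argument there has to avoid.
Hecke modifications are used in a similar way in \cite{BG} to prove local acyclicity, and our slices are close to the local models of \cite{BFGM,Sch2}.

Section \ref{zeta-sec} contains general facts on integrals over singular varieties. In Section \ref{comp-sec} we construct the compactification and prove its local triviality.
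Section \ref{lim-sec} describes its boundary points. The main theorems are stated and proved in Section \ref{appl-sec}.

\section{Local zeta integrals}\label{zeta-sec}

\subsection{Models}

We use the normalized absolute value on $F$. Set $\zeta_F(s)=(1-q^{-s})^{-1}$ if $F$ is non-archimedean with residue field of order $q$, and
$\zeta_\R(s)=\Gamma(s/2)$, $\zeta_\C(s)=\Gamma(s)$. By Tate's thesis, $\zeta_F(s)^{-1}|t|^sd^*t$ extends from $\Re(s)>0$ to an entire family of distributions on $F$.
In the non-archimedean case smooth functions are the locally constant ones.
When applied to $F$-points, the words ``near'' and ``closure'' refer to the topology coming from $F$.

\begin{definition}
A {\it model} is a normal $F$-variety $\ov{Y}$ (not necessarily connected) together with a smooth dense open subset $Y$, an invertible function $f$ and a nowhere vanishing top form $\eta$ on $Y$,
and finitely many functions $d_i:\ov{Y}(F)\to\Z\cup\{-\infty\}$. We write $\mu_\kappa=|f|^\kappa|\eta|$ for the resulting measure on $Y(F)$, and $Z$ for the closure of $Y(F)$ in $\ov{Y}(F)$.
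\end{definition}

Let $N$ be a finite family of functions $a(\kappa)=d(\kappa-\kappa_0)$, with $d>0$ and $\kappa_0\in\R$. Set $\La_N(\kappa)=\prod_{a\in N}\zeta_F(a(\kappa))$.

\begin{definition}
Let $z\in\ov{Y}(F)$, and embed an affine neighborhood of $z$ as a closed subvariety of $\A^n$. The model is {\it $N$-regular at $z$} if, on some neighborhood of $z$ in $F^n$,
the measure $\mu_\kappa$ is locally finite whenever $\Re a(\kappa)>0$ for all $a\in N$, and $\La_N(\kappa)^{-1}\mu_\kappa$ extends to an entire family of distributions.
\end{definition}

This does not depend on the embedding, and remains true if $N$ is enlarged. It holds with $N=\emptyset$ if $z\in Y(F)$ or $z\notin Z$.

Two pointed models are called {\it equivalent} if they are connected by a chain of the following operations and their inverses: passing to an \'etale neighborhood of the marked point;
taking the product with an affine space; multiplying $f$ and $\eta$ by functions on $\ov{Y}$ invertible at the marked point.
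The functions $d_i$ are required to correspond near the marked points.
Equivalence preserves $N$-regularity, as well as local finiteness of $\mu_\kappa$ for a given $\kappa$.

\subsection{Contracting actions}

\begin{lemma}\label{contr-lem}
Let $\ov{Y}$ be an affine model with an action $(t,w)\mapsto t*w$ of the multiplicative monoid $\A^1$. Suppose that $\G_m$ preserves $Y$, and that pull-back by $t$ multiplies
$f$ by $t^d$ and $\eta$ by $t^{-d\kappa_0}$, where $d>0$. Set $a(\kappa)=d(\kappa-\kappa_0)$, and let $z\in Z$ be a fixed point.

\noindent
(i) If the model is $N$-regular at all non-fixed points near $z$, then it is $N\sqcup\{a\}$-regular at $z$.

\noindent
(ii) For real $\kappa\le\kappa_0$, every neighborhood of $z$ has infinite measure.
\end{lemma}

\begin{proof}
Embed $\ov{Y}$ equivariantly into a representation $V_0\oplus V_1$, where $V_0$ is trivial and $V_1$ has positive weights. Since $d\ne0$, the set $Y$ does not meet $V_0$.
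Let $W_0\times W_1$ be a small neighborhood of $z$. The action of $F^*$ on $V_1\setminus0$ is proper and cocompact. So we can choose a non-negative function in $C_c^\infty(W_1\setminus0)$
which does not vanish identically on any orbit. Dividing it by its integral over the orbits, we get a function $\beta$ with $\int_{F^*}\beta(t*v)d^*t=1$ for all $v\ne0$.
View $\beta$ as a function on $V_0\oplus V_1$. By homogeneity, for $\Phi\in C_c^\infty(W_0\times W_1)$ we have
\begin{equation}\label{polar-eq}
\int\Phi\,\mu_\kappa=\int_{F^*}\Big(\int\beta(w)\Phi(t*w)\,\mu_\kappa(w)\Big)|t|^{a(\kappa)}d^*t,
\end{equation}
provided the integrand is non-negative or one side converges absolutely.

The map $t\mapsto\beta\cdot\Phi(t*\cdot)$ is a smooth compactly supported function on all of $F$, with values in $C_c^\infty(W_0\times(W_1\setminus0))$.
In the situation of (i), the inner integral divided by $\La_N(\kappa)$ is therefore smooth and compactly supported in $t\in F$, and entire in $\kappa$.
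Both the convergence and the continuation now follow from Tate's result.

For (ii), take $\Phi\ge0$ with $\Phi(z)>0$. Since $z\in Z$, the measure $\beta\mu_\kappa$ is nonzero over every neighborhood of $z$ in $V_0$.
So for small $t$ the inner integral in \eqref{polar-eq} is bounded below by a positive constant, and the outer integral diverges.
\end{proof}

\subsection{Isotopies and a product criterion}

\begin{definition}
An {\it isotopy} of a model at $z\in\ov{Y}(F)$ is a morphism $m$ from the henselization of $\ov{Y}\times\A^1$ at $(z,0)$ to $\ov{Y}$, such that $m(w,0)=w$, $m^{-1}(Y)=Y\times\A^1$,
and $d_i(m(w,\tau))=d_i(w)$ for all $i$ and all $F$-points $(w,\tau)$ near $(z,0)$. Its {\it velocity} is $\partial_\tau m(z,0)$.
We write $\Mov_z\sub T_z\ov{Y}$ for the span of all velocities.
\end{definition}

The next statement is a version of Zariski's lemma on derivations.

\begin{lemma}\label{prod-lem}
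Let $h$ be a morphism from a Zariski neighborhood of $z$ to $\A^n$, such that $h(z)=0$ and $dh(\Mov_z)=F^n$. Set $\Sigma=h^{-1}(0)$.
Then a Zariski neighborhood of $z$ in $\Sigma$ is a model, with the open subset $Y\cap\Sigma$, the restrictions of $f$ and $d_i$, and the form $\eta_\Sigma=\eta/(dh_1\wedge\ldots\wedge dh_n)$.
There is a retraction $\rho$ of the henselization of $\ov{Y}$ at $z$ onto that of $\Sigma$, such that $(\rho,h)$ identifies the germs of the models $\ov{Y}$ and $\Sigma\times\A^n$,
up to multiplication of $f$ and $\eta$ by units. In particular, $(\ov{Y},w)$ is equivalent to $(\Sigma,\rho(w))$ for $w$ near $z$.
\end{lemma}

\begin{proof}
We work with henselizations. Composing $n$ isotopies, we get $m:\ov{Y}\times\A^n\to\ov{Y}$ such that $\partial_\tau(h\circ m)(z,0)$ is invertible.
The map $(w,\tau)\mapsto(m(w,\tau),\tau)$ is the identity modulo $\tau$, so it is an automorphism. By Hensel's lemma, the subscheme $h\circ m=0$ is the graph of a map $\tau_0:\ov{Y}\to\A^n$,
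and $\tau_0$ vanishes on $\Sigma$. Our automorphism carries this graph onto $\Sigma\times\A^n$.
Thus $\rho(w)=m(w,\tau_0(w))$ is a retraction preserving $Y$ and the $d_i$, and $(\rho,\tau_0)$ is an isomorphism taking $\Sigma$ to $\Sigma\times0$.
It follows that $\tau_0$ and $h$ generate the same ideal, so $(\rho,h)$ is an isomorphism as well.

Let $u$ be one of the ratios $f/\rho^*f$ and $\eta/(\rho^*\eta_\Sigma\wedge dh_1\wedge\ldots\wedge dh_n)$. It is invertible on $(Y\cap\Sigma)\times\A^n$ and equals $1$ for $h=0$.
The components of its divisor have the form $D\times\A^n$, where $D$ is a prime divisor of $\Sigma$. Localizing at the generic point of $D\times0$, we see that the order of $u$ along $D\times\A^n$
is the order of $u|_{h=0}$ along $D$, which is zero. By normality, $u$ is a unit.
\end{proof}

\section{Compactification of orbits}\label{comp-sec}

\subsection{Parabolic reductions}\label{par-sec}

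Bundles and their reductions are defined over $F$, unless stated otherwise. All of them carry an identification of the induced $G/G'$-bundle with $L_0$.
Set $\fg=\Lie(G')$, so that the tangent complex of $\Bun$ at $E$ is $R\Gamma(C,\fg_E)[1]$. For a parabolic $P\sub G$ set $\fp=\Lie(P\cap G')$.
A {\it chart} is a smooth morphism from a variety to $\Bun$. The bundle corresponding to a point $x$ of a chart is denoted by $E_x$.

\begin{definition}
We call $E\in\Bun(F)$ {\it very stable} if $H^1(C,(\fg/\fp)_{E_P})=0$ for every reduction $E_P$ of $E$ to a parabolic subgroup. Such bundles form the set $\Bun^{vs}(F)$.
\end{definition}

The Serre dual of this $H^1$ consists of nilpotent Higgs fields, so every bundle that is very stable in the sense of \cite{BK,BKP} is very stable in our sense.
In characteristic zero (by the Jacobson--Morozov theorem over $F(C)$), and for $\GL_n$ in any characteristic, our condition says exactly that $E$ has no nonzero nilpotent Higgs field defined over $F$.
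In these cases it is an open condition on the $F$-points of a chart.

Fix a split maximal torus $T\sub G'$ and simple roots $\alpha_1,\ldots,\alpha_r$. Let $\la_i$ be the primitive cocharacter of $T$ which is a positive multiple of the $i$th fundamental coweight.
It defines a grading $\fg=\bigoplus_k\fg_k$ and opposite maximal parabolics $P_i,P_i^-\sub G$, with $\fp_i=\fg_{\ge0}$ and with Levi subgroup $M_i$.
Define the {\it degree} of an $M_i$-bundle $E_M$ to be $\sum_kk\deg(\fg_k)_{E_M}$. The degree of a $P_i$-bundle or of a $P_i^-$-bundle is that of its Levi quotient. For $d>0$ set
$$\ell_i=\sum_{k>0}k\dim\fg_k,\qquad \kappa_{i,d}=\frac12-\frac{(g-1)\ell_i}{d}.$$
By Riemann--Roch, for $E_M$ of degree $d$ we have
\begin{equation}\label{RR-eq}
\sum_kk\,\chi((\fg_k)_{E_M})=d,\qquad\sum_{k>0}k\,\chi((\fg_k)_{E_M})=\frac d2-(g-1)\ell_i.
\end{equation}
The characters of $M_i$ trivial on the center of $G$ form a group of rank one. So if such a character is positive on $\la_i$, the degree of the associated line bundle is a fixed positive multiple of $d$.

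\begin{definition}\label{N-def}
Let $E$ be very stable, and let $\UU\sub\Bun$ be an open substack of finite type. The set $N(E,\UU)$ consists of the pairs $(i,d)$ for which there exist a $P_i^-$-reduction of $E$
and a $P_i$-reduction of some $E_1\in\UU(F)$, with isomorphic Levi quotients of degree $d$. We denote by $N(\UU)$ the union of these sets over all very stable $E$.
\end{definition}

For such a pair $\chi(\fg/\fp_i^-)\ge0$, which forces $d>0$. Hence $\kappa_{i,d}<1/2$. The degrees of $P_i$-reductions in a bounded family are bounded above, so $N(\UU)$ is finite.
When applying Section \ref{zeta-sec}, we let $(i,d)$ stand for the function $d(\kappa-\kappa_{i,d})$.

We will use the Rees construction in the following form (see \cite[Sec.\ 1]{He}); we drop the index $i$. Let $E_M$ be an $M$-bundle and $E_0$ the induced $G$-bundle.
Given a $P$-bundle with Levi quotient $E_M$, conjugation of its transition functions by $\la(t)$ produces a $\G_m$-equivariant family of $G$-bundles over $\A^1$.
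Its special fiber is $E_0$, with $\G_m$ acting through $\la$. Every equivariant family with this special fiber arises in this way. The same holds for $P^-$ and $\la^{-1}$.

Now choose an open substack $[X/H]$, with $H$ a general linear group, and $x_0\in X(F)$ representing $E_0$. We obtain a cocharacter $\wt{\la}:\G_m\to\Aut(E_0)=H_{x_0}$.
Equivariant vector bundles on $\A^1$ are split, so we get:
\begin{itemize}
\item[(R)] the $P$-bundles (resp., $P^-$-bundles) with Levi quotient $E_M$ are exactly those given by points $x\in X(F)$ such that $\wt{\la}(t)x\to x_0$ as $t\to0$ (resp., $t\to\infty$).
\end{itemize}
The component of the fixed locus of $\wt{\la}$ through $x_0$ parametrizes $M$-bundles of constant degree, and (R) applies to each of its $F$-points.

\subsection{The wonderful compactification}

We refer to \cite[Sec.\ 6.1]{BrK} for the following facts. Let $\ov{G}\sub\PP(\End V)$ be the wonderful compactification of $G_{ad}$.
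Here $V$ is a representation of $G_{ad}$ with a regular highest weight $\sigma$ of multiplicity one. One can take an irreducible one in characteristic zero, and the tensor square of the Steinberg module otherwise.
For $\eps\in\A^r$, let $e(\eps)\in\End V$ act on the weight space of weight $\sigma-\sum n_j\alpha_j$ by $\prod\eps_j^{n_j}$.
\begin{itemize}
\item[(W1)] The map $G\times\A^r\times G\to\ov{G}$, $(g_1,\eps,g_2)\mapsto[g_1e(\eps)g_2^{-1}]$, is smooth and surjective. The complement of $G_{ad}$ is the union of the divisors $D_i$ given by $\eps_i=0$.
\item[(W2)] For $J\sub\{1,\ldots,r\}$ set $P_J=\bigcap_{j\in J}P_j$ and $P^-_J=\bigcap_{j\in J}P^-_j$. The rule $[g_1e(\eps)g_2^{-1}]\mapsto(g_1P_J,g_2P_J^-)$ defines an equivariant morphism
$\bigcap_{j\in J}D_j\to G/P_J\times G/P_J^-$.
\end{itemize}
In particular, we have $p_i:D_i\to G/P_i$. Let $V^i\sub V$ be the subspace on which $\la_i$ has the top weight.
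\begin{itemize}
\item[(W3)] A point $[s]\in\ov{G}$ lies in $D_i$ and has $p_i([s])=P_i$ if and only if the image of $s$ is contained in $V^i$.
\end{itemize}
Only the ``if'' part of (W3) needs a comment. For $s=g_1e(\eps)g_2^{-1}$, the image contains $g_1v_\sigma$, where $v_\sigma$ is the highest vector.
Since $\sigma$ is regular, the Bruhat decomposition shows that $g_1\in P_i$. So the image of $e(\eps)$ lies in $V^i$, which forces $\eps_i=0$.

For a positive root $\alpha=\sum n_j\alpha_j$ set $\eps^\alpha=\prod\eps_j^{n_j}$. The equation $\ga_1e(\eps)=e(\eps)\ga_2$ holds for the following elements $(\ga_1,\ga_2)$ of $G'\times G'$,
as one checks for invertible $\eps$:
\begin{equation}\label{stab-eq}
(x_\alpha(u),x_\alpha(\eps^\alpha u)),\qquad(x_{-\alpha}(\eps^\alpha u),x_{-\alpha}(u)),\qquad(\delta(1+u),\delta(1+u)).
\end{equation}
Here $x_{\pm\alpha}$ are the root subgroups and $\delta$ is a cocharacter of $T$.

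\subsection{The model attached to two charts}\label{model-sec}

Let $S$ and $R$ be charts. The smooth variety $Y=S\times_{\Bun}R$ parametrizes triples $(x,y,\iota)$, where $\iota:E_y\to E_x$ is an isomorphism.
Working locally, choose generators $\theta_S$, $\theta_R$ of the pull-backs of $\om$, a generator $\nu$ of $\om_{S/\Bun}$, and \'etale coordinates on $R$ with volume form $dy$. Set
$$f=\iota^*\theta_S/\theta_R,\qquad\eta=\nu\wedge dy.$$
If $S$ is open in $X$, where $[X/H]\sub\Bun$, we take for $\nu$ the invariant form which gives the Haar measure. Then
\begin{equation}\label{I-eq}
\pi_\kappa(\varphi|\theta_S|^\kappa)(E_y)=I_\kappa(\varphi)(y)\cdot|\theta_R|^\kappa,\qquad I_\kappa(\varphi)(y):=\int_{Y_y(F)}\varphi\,|f|^\kappa|\nu|.
\end{equation}

Let $Q$ be the scheme of triples $(x,y,[s])$, where $s:V_{E_y}\to V_{E_x}$ is a nonzero morphism with values in the affine cone over $\ov{G}$, taken up to a scalar.
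It is closed in the projective bundle $\bP\to S\times R$ with fibers $\PP\Hom(V_{E_y},V_{E_x}(\Delta))$, where $\Delta$ is a large effective divisor.
The function $\det(s)$ is constant on $C$. Hence the open subscheme $Q^0$ where it is nonzero parametrizes isomorphisms of the induced $G_{ad}$-bundles.
The map $Y\to Q^0$ is finite. Indeed, its fibers are the schemes of sections of torsors over $C$ under the center of $G'$, so it is affine and satisfies the valuative criterion of properness.

Define $\ov{Y}$ to be the normalization of $Q$ in $Y$. It is finite over $Q$, hence proper over $S\times R$, and the preimage of $Q^0$ in it is the dense open subset $Y$.
Let $z\in\ov{Y}(F)$ lie over $(x,y,[s])$. If $s$ takes values in the cone over $D_i$, then $p_i$ gives a $P_i$-reduction of $E_x$ away from the zeros of $s$.
It extends to $C$, and we let $d_i(z)$ be its degree. Otherwise we set $d_i(z)=-\infty$. Note that $z\in Y(F)$ exactly when all $d_i(z)$ equal $-\infty$.

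In this way $\ov{Y}$ becomes, locally, a model. Normalization commutes with smooth base change, so $\ov{Y}$ pulls back under smooth morphisms of charts.
Any two charts receive smooth maps from their fiber product. Hence, up to equivalence of pointed models, we may replace $S$ and $R$ by any other charts having $F$-points that represent $E_x$ and $E_y$.

\subsection{Isotopies from Hecke modifications}

\begin{prop}\label{hecke-prop}
Let $z\in\ov{Y}(F)$ lie over $(x,y)$, and let $K\sub T_xS\oplus T_yR$ be the image of $\Mov_z$.

\noindent
(i) If $E_y$ is very stable, then $K$ surjects onto $T_yR$.

\noindent
(ii) Suppose $d_i(z)\ne-\infty$, and let $E_P$ be the corresponding reduction of $E_x$. Then $(v,0)\in K$ for every $v\in T_xS$ whose class in $H^1(C,\fg_{E_x})$ comes from $H^1(C,(\fg_{>0})_{E_P})$.
\end{prop}

\begin{proof}
{\bf Step 1}. By (W1), there is an \'etale map $\Omega\to\ov{Y}\times C$, with $\Omega$ affine and with image meeting $z\times C$, over which the two bundles have frames such that $[s]=[e(\eps)]$ for some $\eps:\Omega\to\A^r$.
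Let $C'$ be a connected component of the fiber of $\Omega$ over $z$.

Infinitely many closed points $c'\in C'$ have the same residue field as their image $c\in C$ (cf.\ \cite{Poo}). Indeed, the separable extension $F(C')/F(C)$ is generated by a nonconstant function,
and all but finitely many points where this function takes a value in $F$ will do. Fix such a point $c'$, a uniformizer $\varpi$ at $c$, and $b\in\OO_{C,c}$.

\step{2} Let $\BB$ be the henselization of $\ov{Y}\times\A^1$ at $(z,0)$, and let $\tau$ be the coordinate on $\A^1$.
Let $\Gamma\sub\BB\times C$ be the connected component through $c$ of the subscheme $\varpi(\varpi+\tau b)=0$. Since $\BB$ is henselian, $\Gamma$ is finite over $\BB$ and lifts to $\Omega_\BB$ through $c'$.
So we can reglue bundles on $\BB\times C$ using an automorphism defined on a neighborhood of this lift, with the lift removed.

We use one of the pairs \eqref{stab-eq} with $u=\tau b/\varpi$. It preserves $s$ and is trivial for $\tau=0$, so we get a deformation over $\BB$ of the universal triple $(E_x,E_y,[s])$.
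Over $Y$ we have $\ga_1=\iota\ga_2\iota^{-1}$, so there the isomorphism $\iota$ deforms too.

Since the charts are smooth, the new pair of bundles is induced by a map $\BB\to S\times R$ which extends the given one for $\tau=0$.
We can take its derivative in $\tau$ at $(z,0)$ to be any lift of the Kodaira--Spencer class. We obtain a map $\BB\to Q$, which lifts to $Y$ over a dense open subset.
Since $\BB$ is normal, it lifts to a map $m:\BB\to\ov{Y}$.

Let us check that $m$ is an isotopy. Regluing does not change the triple at the generic point of $C$, so it preserves $Y$ and each condition $d_j=-\infty$.
At a point with $d_j\ne-\infty$ we have $\eps_j=0$. Hence the first frame is compatible with the $P_j$-reduction, and $\ga_1\in P_j$.
Every character of $P_j$ sends $\ga_1$ to a power of $(\varpi+\tau b)/\varpi$, whose divisor along $\Gamma$ has degree zero. So $d_j$ does not change.

\step{3} Let $(X_1,X_2)$ be the derivative of the chosen pair \eqref{stab-eq} at $u=0$. Up to a sign, the Kodaira--Spencer class of $m$ in $H^1(C,\fg_{E_x}\oplus\fg_{E_y})$
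is given by the principal part $b\varpi^{-1}(X_1,X_2)$ at $c$. By Step 2, $K$ contains the full preimage of the span of these classes.

Suppose $(\xi,\phi)\in H^0(C,(\fg^*_{E_x}\oplus\fg^*_{E_y})\ot\om_C)$ annihilates all of them. Then $\xi(X_1)+\phi(X_2)$ vanishes at infinitely many points of $C'$, hence identically. Explicitly, for $\alpha>0$,
$$\xi(X_\alpha)+\eps^\alpha\phi(X_\alpha)=0,\qquad\eps^\alpha\xi(X_{-\alpha})+\phi(X_{-\alpha})=0,\qquad(\xi+\phi)|_{\Lie(T)}=0,$$
where $X_{\pm\alpha}$ are the root vectors. Let $J$ be the set of $j$ such that $\eps_j$ vanishes identically on $C'$.
If $i\in J$, the first equation shows that $\xi$ annihilates $(\fg_{>0})_{E_P}$. This proves (ii).
If $\xi=0$, then $\phi$ annihilates the subbundle $\fp_J^-$ associated with the reduction of $E_y$ given by (W2).
Thus $\phi\in H^1(C,\fg/\fp_J^-)^*$, which is zero for very stable $E_y$. This proves (i).
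\end{proof}

Applying Lemma \ref{prod-lem} to the coordinates on $R$, we get the following.

\begin{cor}\label{triv-cor}
Let $E_y$ be very stable. Near every $F$-point $z$ over $y$, the model $\ov{Y}$ is \'etale locally isomorphic over $R$ to $\ov{Y}_y\times R$, up to multiplication of $f$ and $\eta$ by units.
In particular, $(\ov{Y},z)$ is equivalent to $(\ov{Y}_y,z)$, where the fiber carries the measure $|f|^\kappa|\nu|$.
\end{cor}

\section{Limits of very stable bundles}\label{lim-sec}

\subsection{A contracting slice}

\begin{prop}\label{slice-prop}
Let $z\in Z$ lie over $(x,y)$, where $E=E_y$ is very stable. Suppose that $d=d_i(z)\ne-\infty$.

\noindent
(i) We have $(i,d)\in N(E,\UU)$ for every open substack $\UU$ of finite type containing $E_x$. In particular, $d>0$.

\noindent
(ii) After a change of the chart $S$, there exist a locally closed $\Sigma\sub\ov{Y}_y$, which is a model as in Lemma \ref{contr-lem} with $a(\kappa)=d(\kappa-\kappa_{i,d})$, and a fixed point $z_1\in\Sigma(F)$, such that
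\begin{itemize}
\item $(\ov{Y},z)$ is equivalent to $(\Sigma,z_1)$;
\item $(\ov{Y},w)$ is equivalent to $(\Sigma,w)$ for all $w\in\Sigma(F)$ near $z_1$;
\item every $w\in\Sigma(F)$ near $z_1$ with $d_i(w)=d$ is a fixed point.
\end{itemize}
\end{prop}

\begin{proof}
We drop the index $i$ from $P_i$, $M_i$ and $\la_i$.

\step{1} Let $E_P$ be the reduction of $E_x$ given by $z$, with Levi quotient $E_M$. Choose $[X/H]$, $x_0$ and $\wt{\la}$ as in (R).
We may assume that $S=X$ and that $\wt{\la}(t)x\to x_0$ as $t\to0$. The group $H$ acts on $\bP$ and on $\ov{Y}$, preserving $Y$, $\eta$ and the $d_j$.

The morphism $s$ takes values in $V^i_{E_P}=V^i_{E_M}$, which is a subbundle of every member of the Rees family. Hence $\wt{\la}(t)z$ has a limit in $Q$, and so also a limit $z_0\in\ov{Y}(F)$.
This is a fixed point which belongs to $Z$. It lies over $(x_0,y,[s_0])$, where $s_0$ takes values in $V^i_{E_M}$. By (W3), the reduction attached to $z_0$ is the one induced from $E_M$.

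\step{2} Let $\Theta$ be the tangent space to $\bP$ at the image of $z_0$. We grade $\Theta$ and $\fh=\Lie(H)$ by $\wt{\la}$.
Since $s_0$ has the top weight, the tangent space to the fiber of $\bP$ has no positive weights. Therefore $\Theta_{>0}\simeq(T_{x_0}X)_{>0}$.

The action map $\fh_{<0}\to\Theta$ is injective. Indeed, an element of its kernel is a section of $(\fg_{<0})_{E_M}$ which preserves $[s_0]$.
By equivariance of $p_i$, it preserves the $P$-reduction, so it is zero.

Set $L=\Theta_{>0}\oplus\fh_{<0}\sub\Theta$, and choose a graded projection $\Theta\to L$. On an invariant affine neighborhood $\bP_0\sub\bP$ of our point,
choose an equivariant map $(h_+,h_-):\bP_0\to L$ which vanishes at that point and has this projection as its differential.
Let $h=(h_+,h_-,h_R)$, where $h_R$ are \'etale coordinates on a neighborhood of $y$ in $R$, vanishing only at $y$.

We claim that $dh$ is surjective on $\Mov_{z_0}$. The $H$-action gives isotopies whose velocities are mapped onto the summand $\fh_{<0}$.
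The space $(T_{x_0}X)_{>0}$ maps to $H^1(C,(\fg_{>0})_{E_M})$, so $(dh_+,dh_R)$ is surjective by Proposition \ref{hecke-prop}. This proves the claim.
Thus Lemma \ref{prod-lem} applies to the affine scheme $\Sigma=h^{-1}(0)\sub\ov{Y}_y$ and gives a retraction $\rho$ near $z_0$.

\step{3} Set $t*w=\wt{\la}(t^{-1})w$. The points of $\bP_0$ for which $\lim_{t\to0}t*w$ exists form a smooth closed subvariety with tangent space $\Theta_{\le0}$.
It is contained in $h_+^{-1}(0)$, so the two coincide in a Zariski neighborhood of our point.
Any closed invariant subset not containing that point can be removed by inverting an invariant function. So we may assume that they coincide, and that all of $\Sigma$ is a model.
Since $\Sigma$ is reduced and finite over $h_+^{-1}(0)$, the action $*$ on $\Sigma$ extends to the monoid $\A^1$.

By \eqref{RR-eq}, $\wt{\la}$ acts with weight $d$ on $\om|_{E_0}=\det R\Gamma(C,\fg_{E_0})$. Choosing $\theta_S$ to be an eigenvector, we get $f(t*w)=t^df(w)$.
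Since $\eta$ is invariant, pull-back by $t$ multiplies $\eta_\Sigma$ by $t^{\wgt(L)}$, where $\wgt$ denotes the sum of the weights. From the exact sequence
$$0\to H^0(C,\fg_{E_0})\to\fh\to T_{x_0}X\to H^1(C,\fg_{E_0})\to0$$
and from \eqref{RR-eq} we find
$$\wgt(L)=\wgt((T_{x_0}X)_{>0})-\wgt(\fh_{>0})=-\sum_{k>0}k\,\chi((\fg_k)_{E_M})=-\frac d2+(g-1)\ell_i.$$
Once we know that $d>0$, this is $-d\kappa_{i,d}$, as required.

\step{4} We prove (i). Since $z_0\in Z$, applying $\rho$ we find points $w_n\in(Y\cap\Sigma)(F)$ converging to $z_0$.
Their images $x_n\in X(F)$ represent $E$, and the fixed points $0*x_n$ converge to $x_0$. For large $n$, by (R), $E$ has a $P^-$-reduction whose Levi quotient is the $M$-bundle of degree $d$ given by $0*x_n$.

By the theorem of Bia{\l}ynicki-Birula, the attracting variety of $\wt{\la}$ in $X$ is smooth over the fixed locus. It contains the point $x$ over $x_0$.
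Hence it contains $F$-points $x'_n$ over $0*x_n$ which converge to $x$. For large $n$ the bundle $E_{x'_n}$ lies in $\UU$, and it has a $P$-reduction with the same Levi quotient.

\step{5} Let $w\in\Sigma(F)$ be near $z_0$, with $d_i(w)=d$. We will show that $w$ is fixed. The point $w_0=0*w$ is also near $z_0$.
Let $(E',[s'])$ and $(E'_0,[s'_0])$ be the data corresponding to $w$ and $w_0$. By (R), $E'$ has a $P^-$-reduction with Levi quotient $E'_M$ of degree $d$, and $E'_0$ is induced from $E'_M$.
The weight of $s'_0$ is locally constant on the fixed locus, so it is the top weight. Thus $s'_0$ is the composition of $s'$ with the quotient map $V_{E'}\to V^i_{E'_M}$.

On the other hand, $s'$ defines a $P$-reduction $E'_P$ of $E'$, also of degree $d$. At the geometric generic point of $C$, in a frame of the $P^-$-reduction, we have $[s'_0]=\lim_{t\to0}\la(t^{-1})[s']$.
By (W3), $\la(t^{-1})p_i([s'])$ tends to the base point of $G/P$. Hence $p_i([s'])$ lies in the open $P^-$-orbit, that is, the two reductions are generically transversal.
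The induced map of line bundles
$$\det V^i_{E'_P}\to\det V^i_{E'_M}$$
vanishes exactly where transversality fails. These line bundles have the same degree. So the reductions are transversal everywhere, and their intersection splits the $P^-$-reduction.

The resulting isomorphism $E'_0\simeq E'$ carries $s'_0$ to $s'$, because $s'$ takes values in $V^i_{E'_P}$.
It respects the $P^-$-reductions and is the identity on their Levi quotients. So it extends to an equivariant isomorphism of Rees families which is the identity at $t=0$.
In other words, there is a map $\ga:\A^1\to H$ such that
$$\ga(0)=1,\qquad\ga(t)=\wt{\la}(t)^{-1}\ga(1)\wt{\la}(t),\qquad t*w=\ga(t)w_0\ \text{ in } Q.$$
The first two conditions show that $\ga$ takes values in the unipotent subgroup $H_{<0}$ with Lie algebra $\fh_{<0}$.
The map $\ga'\mapsto h_-(\ga'w_0)$ on $H_{<0}$ is defined and \'etale at $1$, since this is true for $w_0=z_0$. It vanishes along the curve $\ga$, so $\ga$ is constant.
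Thus the image of $w$ in $Q$ is fixed. Since $\ov{Y}\to Q$ is finite, $w$ is fixed.

\step{6} Set $z_1=\rho(\wt{\la}(t)z)$ for a small $t\in F^*$. Then $(\Sigma,z_1)$ is equivalent to $(\ov{Y},z)$, and $d_i(z_1)=d$. By Step 5, $z_1$ is fixed.
The other assertions of (ii) hold near $z_0$, hence near $z_1$.
\end{proof}

\subsection{Existence of limits}

The following is a converse to Proposition \ref{slice-prop}(i).

\begin{prop}\label{exist-prop}
Let $x\in S(F)$ and $y\in R(F)$. Suppose that $E_x$ has a $P_i$-reduction $E_P$, that $E_y$ has a $P_i^-$-reduction, and that their Levi quotients are isomorphic, of degree $d$.
Then there is a point $z\in Z$ over $(x,y)$ with $d_i(z)=d$.
\end{prop}

\begin{proof}
By (R), we may assume that $S=R=X$, and that $\wt{\la}(t)x$ and $\wt{\la}(t)^{-1}y$ both tend to $x_0$ as $t\to0$.
Choose an equivariant \'etale map from an invariant affine neighborhood of $x_0$ to $T_{x_0}X$. By Luna's fundamental lemma, which holds for $\G_m$ over any field (see \cite{AHR}),
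after shrinking it is a base change of an \'etale map of the quotients. So it identifies an $F^*$-invariant neighborhood of $x_0$ in $X(F)$ with an invariant neighborhood of $0$ in $T_{x_0}X$.

In these coordinates $x$ has only positive weights and $y$ has only negative weights. For small $t\in F^*$ set
$$x_t=x+\wt{\la}(t)^{-1}y,\qquad y_t=\wt{\la}(t)x+y.$$
Then $(x_t,y_t)\to(x,y)$, and $\wt{\la}(t)^{-1}$ gives an isomorphism $\iota_t:E_{y_t}\to E_{x_t}$. By properness, the points $(x_t,y_t,\iota_t)$ have a limit point $z\in Z$, lying over some $(x,y,[s])$.

Trivialize the universal bundle associated with $V$ by eigenvectors of $\wt{\la}$, on an invariant open subset of $X\times C$ which meets $x_0\times C$. This subset also meets $x\times C$ and $y\times C$.
In this frame $\iota_t$ is diagonal, and after rescaling it tends to the projector onto the span of the vectors of top weight. Over $x$ this span is $V^i_{E_P}$.
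Hence $s$ takes values in $V^i_{E_P}$, and $d_i(z)=d$ by (W3).
\end{proof}

\section{Application to Schwartz densities}\label{appl-sec}

\subsection{The local result}

\begin{prop}\label{local-prop}
Let $z\in\ov{Y}(F)$ lie over $(x,y)$, where $E=E_y$ is very stable and $E_x\in\UU$. Then the model $\ov{Y}_y$ is $N(E,\UU)$-regular at $z$.
\end{prop}

\begin{proof}
We may assume that $z\in Z$. Let $N(z)$ be the set of pairs $(i,d)$, with $d\in\Z$, such that every neighborhood of $z$ contains a point $z'\in Z$ with $d_i(z')=d$.
This set is an invariant of equivalence. By Corollary \ref{triv-cor}, the points $z'$ can be taken over $y$. So $N(z)\sub N(E,\UU)$ by Proposition \ref{slice-prop}(i).
The same proposition shows that only finitely many pairs occur near $z$, so $N(z')\sub N(z)$ for $z'\in Z$ near $z$.

We prove that $\ov{Y}$, or equivalently $\ov{Y}_y$, is $N(z)$-regular at $z$. We use induction on the cardinality of $N(z)$, for all charts $S$ at once.
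If $z\in Y(F)$ there is nothing to prove. Otherwise $d=d_i(z)\ne-\infty$ for some $i$. Take $(\Sigma,z_1)$ from Proposition \ref{slice-prop}(ii).
The non-fixed points near $z_1$ form an open subset of $\Sigma(F)$ on which $d_i\ne d$. So each such point $w$ either lies outside $Z$, or satisfies
$$N(w)\sub N(z)\setminus\{(i,d)\}.$$
By induction, $\Sigma$ is $(N(z)\setminus\{(i,d)\})$-regular at these points. It remains to apply Lemma \ref{contr-lem}(i).
\end{proof}

\subsection{Main theorems}

Let $\UU=[X/H]$ be an open substack of finite type in $\Bun$. The space $\Sch(X,|\om|^\kappa)$ is spanned by the sections $\varphi|\theta_S|^\kappa$, where $S\sub X$ is an affine open subset and $\varphi\in\Sch(S(F))$.
Here $\varphi$ is locally constant with compact support if $F$ is non-archimedean, and is a Schwartz function in the sense of \cite{AG} otherwise.
The space $\Sch(\UU,|\om|^\kappa)$ consists of the $H(F)$-coinvariants, separated in the archimedean case (see \cite[Sec.\ 2]{BKP}).

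Holomorphic dependence on $\kappa$ and smoothness in $E$ refer to the functions $I_\kappa(\varphi)(y)$ of \eqref{I-eq}, on the set $R^{vs}\sub R(F)$ of very stable points of an arbitrary chart.
Recall that for a finite set $N$ of pairs,
$$\La_N(\kappa)=\prod_{(i,d)\in N}\zeta_F\big(d(\kappa-\kappa_{i,d})\big).$$

\begin{theorem}\label{main-thm}
Let $E\in\Bun(F)$ be very stable.

\noindent
(i) The integral $\pi_\kappa(\varphi)(E)$ converges absolutely for all $\varphi\in\Sch(X,|\om|^\kappa)$ if and only if
$$\Re(\kappa)>\kappa_{i,d}\quad\text{for all }(i,d)\in N(E,\UU).$$

\noindent
(ii) The functional $\varphi\mapsto\La_{N(E,\UU)}(\kappa)^{-1}\pi_\kappa(\varphi)(E)$ extends to an entire function of $\kappa$.

\noindent
(iii) The maps $\La_{N(\UU)}(\kappa)^{-1}\pi_\kappa$ extend to an entire family of linear maps
$$\Sch(\UU,|\om|^\kappa)\to C^\infty(\Bun^{vs}(F),|\om|^\kappa).$$
\end{theorem}

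\begin{proof}
{\bf Step 1}. We begin with divergence. Let $(i,d)\in N(E,\UU)$, let $x\in S(F)$ represent a bundle $E_1$ as in Definition \ref{N-def}, and let $E=E_y$.
Proposition \ref{exist-prop} gives $z\in Z$ over $(x,y)$ with $d_i(z)=d$. By Proposition \ref{slice-prop}(ii), Lemma \ref{contr-lem}(ii) and Corollary \ref{triv-cor},
\begin{equation}\label{div-eq}
I_\kappa(\varphi)(y)=+\infty\quad\text{if }\kappa\le\kappa_{i,d},\ \varphi\ge0\text{ and }\varphi(x)>0.
\end{equation}
This proves the ``only if'' part of (i).

\step{2} If $\varphi\in C_c^\infty(S(F))$, its pull-back to $\ov{Y}_y(F)$ has compact support. So the rest of (i), and (ii), follow for such $\varphi$ from Proposition \ref{local-prop} by a partition of unity.

Suppose $F$ is non-archimedean. By properness, over a neighborhood of $y$ the pull-back of $\varphi$ to $\ov{Y}(F)$ is a finite sum of locally constant functions,
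each compactly supported in one of the product neighborhoods of Corollary \ref{triv-cor}. In the product coordinates, these functions and the absolute values of the units do not depend on the point $y'\in R(F)$ near $y$.
Hence $I_\kappa(\varphi)$ is constant on a neighborhood of $y$ which is independent of $\kappa$.

\step{3} Suppose $F$ is archimedean. We have to prove smoothness and to allow arbitrary Schwartz functions.
Let $\wt{Y}\to\ov{Y}$ be a resolution which is an isomorphism over $Y$, such that $\wt{Y}\setminus Y$ is a divisor with simple normal crossings.
Choose it functorially with respect to smooth morphisms (see \cite[Thms.\ 3.35, 3.36]{Ko}).
By Corollary \ref{triv-cor}, the pair $(\wt{Y},Y)$ is then \'etale locally a product over $R$ at every $F$-point $p$ above $R^{vs}$.
So $p$ has an affine neighborhood $W_p$ with an \'etale map $(w,y):W_p\to\A^k\times R$, such that $w(p)=0$ and
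$$f=u_1\prod_jw_j^{m_j},\qquad\nu=u_2\prod_jw_j^{n_j}\,dw,$$
where $u_1$ and $u_2$ are units. By Step 2, we have $m_j\Re(\kappa)+n_j>-1$ on the half-plane given in (i) for the bundle below $p$. This half-plane contains $\Re(\kappa)\ge1/2$.

Schwartz functions are preserved by proper pull-backs, by \'etale push-forwards, and by multiplication by $|u_1|^\kappa|u_2|$.
They also admit partitions of unity for finite Zariski coverings.
Let $\varphi\in\Sch(S(F))$. Cover $\wt{Y}_y(F)$ by finitely many $W_p$ with $p$ above $y$. This expresses $I_\kappa(\varphi)(y)$ as a finite sum of integrals
\begin{equation}\label{tate-eq}
\int_{F^k}\Psi_\kappa\cdot\prod_j|w_j|^{m_j\kappa+n_j}\,dw,
\end{equation}
where $\Psi_\kappa$ is a Schwartz function. The convergence in (i) follows.

Next, let $\psi\in C_c^\infty(R^{vs})$. The pull-back of $\varphi\psi$ to $\wt{Y}(F)$ is a Schwartz function whose support is covered by finitely many $W_p$.
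So for $\Re(\kappa)\ge1/2$ the function $\psi I_\kappa(\varphi)$ is a finite sum of integrals \eqref{tate-eq}, where now $\Psi_\kappa$ is a Schwartz function of $(w,y)$, entire in $\kappa$ and continuous in $\varphi$.
By Tate's result, $I_\kappa$ extends to a meromorphic family of continuous maps $\Sch(S(F))\to C^\infty(R^{vs})$.

By Step 2, the polar coefficients of $\La_{N(E_y,\UU)}^{-1}I_\kappa(\cdot)(y)$ vanish on the dense subspace $C_c^\infty(S(F))$. Hence they vanish, which proves (ii).
Consequently, the polar coefficients of $\La_{N(\UU)}^{-1}I_\kappa(\varphi)$ vanish at every point of $R^{vs}$, so this function is entire.

\step{4} For $\Re(\kappa)\ge1/2$, the integrals $I_\kappa$ are compatible with shrinking $S$, with changing $\theta_S$, $\theta_R$ and $R$, and with translations by $H(F)$.
These identities persist under analytic continuation. So for every $\kappa$ the normalized maps glue to an $H(F)$-invariant map on $\Sch(X,|\om|^\kappa)$, which is continuous in the archimedean case.
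This proves (iii).
\end{proof}

\begin{theorem}\label{sharp-thm}
(i) Let $E$ be very stable. If $E$ has a reduction to a proper parabolic subgroup, then $\pi_\kappa(\varphi)(E)$ converges absolutely for all $\UU$ and all $\varphi$ if and only if $\Re(\kappa)\ge1/2$.
Otherwise it converges for all $\kappa\in\C$.

\noindent
(ii) Assume that $F$ has characteristic zero or that $G=\GL_n$. Then for each $(i,d)\in N(\UU)$ the family $\pi_\kappa$ on $\UU$ has a pole at $\kappa_{i,d}$.
If $F$ is non-archimedean, these are all of its real poles, and the order of each pole is at most the semisimple rank of $G$.
\end{theorem}

\begin{proof}
(i) Every $P_i^-$-reduction of $E$ contributes to $N(E,\UU)$ as soon as $\UU$ contains the bundle induced from its Levi quotient.
By Theorem \ref{main-thm}(i), it is enough to show that if one such reduction exists, then their degrees are unbounded.
These reductions are the $F(C)$-points of the generic fiber of $E/P_i^-$, and the degree is a positive multiple of the height with respect to its anticanonical bundle, which is ample.
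A twisted flag variety with a rational point contains an open affine space. So it receives a nonconstant map from $\PP^1_{F(C)}$, and the height is unbounded on $\PP^1(F(C))$.

\noindent
(ii) The data of Definition \ref{N-def} give an $F$-point of the smooth stack $\Bun_{P_i}\times_{\Bun_{M_i}}\Bun_{P_i^-}$.
Under our assumptions, the conditions on $E$ and $E_1$ hold at all nearby $F$-points. Since $g\ge2$, semistable $M_i$-bundles are dense.
So we may assume that the common Levi quotient is semistable. Then the reduction of $E_1$ is its Harder--Narasimhan reduction.

Set $(\la,\la')=\sum_\alpha\langle\alpha,\la\rangle\langle\alpha,\la'\rangle$, the sum being over all roots, and $c_j=(\la_i,\la_j)/(\la_i,\la_i)$.
A $P_j$-reduction with slope $\la'$ in the sense of \cite{Sch1} has degree $(\la_j,\la')$.
By the comparison theorem of \cite{Sch1}, the slope of the Harder--Narasimhan reduction exceeds that of any other reduction by a non-negative combination of simple coroots.
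Hence, for each $j$, all $P_j$-reductions of $E_1$ over $\ov{F}$ have degree at most $c_jd$. This condition defines an open substack $\UU'\sub\UU$ containing $E_1$ (see \cite{Sch1,DG}).

The sum of the roots in the unipotent radical of $P_i$ is the functional $\ell_i(\la_i,\cdot)/(\la_i,\la_i)$, and the other positive roots are non-negative on $\la_j$. So $\ell_j\ge c_j\ell_i$.
It follows that $\kappa_{j,d'}\le\kappa_{i,d}$ for all $(j,d')\in N(E,\UU')$.

Take $\varphi\ge0$ supported over $\UU'$ and positive at a point representing $E_1$. Then $I_\kappa(\varphi)(y)$ converges for $\kappa>\kappa_{i,d}$.
By \eqref{div-eq} and Fatou's lemma, it tends to $+\infty$ as $\kappa$ decreases to $\kappa_{i,d}$. So $\kappa_{i,d}$ is a pole.
The last assertion follows from Theorem \ref{main-thm}(iii), because for a fixed $i$ the numbers $\kappa_{i,d}$ are distinct.
\end{proof}

\subsection{Corollary for vector bundles}

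Let $G=\GL_n$, with $n\ge2$. For $n=2$, following \cite{BKP}, let $\Bun^{\le m}$ be the open substack of bundles all of whose line subbundles have degree at most $m$.

\begin{cor}\label{vb-cor}
(i) Let $E$ be a very stable vector bundle. The integrals $\pi_\kappa(\varphi)(E)$ converge absolutely for all $\varphi\in\Sch(X,|\om|^\kappa)$ if and only if
$$\Re(\kappa)>\frac12-\frac{g-1}{2(\mu(E/B)-\mu(B))}$$
for every proper nonzero subbundle $B\sub E$ with $B\oplus E/B\in\UU$.

\noindent
(ii) Let $n=2$ and $\UU=\Bun^{\le m}$, where $2m-\deg(L_0)\ge g-1$ and $C$ has a line bundle of degree $m$. If
$$\Re(\kappa)>\frac12-\frac{g-1}{2(2m-\deg(L_0))},$$
then the integrals converge at every very stable bundle. Otherwise there is a $\varphi$ for which they fail to converge absolutely on a nonempty open set of very stable bundles.
\end{cor}

\begin{proof}
(i) A $P_i^-$-reduction of $E$ is a subbundle $B$. Set $A=E/B$, so that $\fg/\fp_i^-$ becomes $B^\vee\ot A$. Since $E$ is very stable, $\Ext^1(B,A)=0$.
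Thus $A\oplus B$ is the only $P_i$-bundle with this Levi quotient. The cocharacter $\la_i$ has a single weight on $B^\vee\ot A$, so $d=2\ell_i(\mu(A)-\mu(B))$. Now apply Theorem \ref{main-thm}(i).

\noindent
(ii) The convergence follows from (i). The line bundles of degree $m$ defined over $F$ are Zariski dense in the Picard variety, so one of them, $A$, satisfies $H^1(C,A^2L_0^{-1})=0$.
Then $\Bun_{P^-}\to\Bun$ is smooth at $A\oplus A^{-1}L_0$. Hence every bundle near $A\oplus A^{-1}L_0$ has a quotient line bundle near $A$.
Very stable bundles of rank $2$ are dense, so among these bundles they form a nonempty open set. It remains to apply \eqref{div-eq} to any $\varphi\ge0$ which is positive at a point representing $A\oplus A^{-1}L_0$.
\end{proof}

\end{document}
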